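\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\br}{\bar\rho}

\begin{document}

\title[The spectral gap of TASEP on a ring]
{A periodic determinant and the spectral gap of TASEP on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formula predicted by Gwa and Spohn for the spectral gap of the totally asymmetric
simple exclusion process with $N$ particles on a ring of $L$ sites. Whenever the numbers of
particles and holes both tend to infinity, the gap is asymptotic to
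$\gamma_*\sqrt{\rho(1-\rho)}\,L^{-3/2}$, where $\rho=N/L$ and $\gamma_*$ is an explicit constant.
We also find the limit, with multiplicities, of the whole spectrum on this scale. The proof
computes the trace of a determinantal transition function by summation by parts, and then
compares all the solutions of the resulting Bethe equations.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

This paper grew out of a formula of K.~Johansson, \cite{Jo}, for last-passage percolation with
geometric weights. If $\mathbf{G}(m)$ is the vector of last-passage times to the points
$(m,1),\dots,(m,n)$, then
\begin{equation}\label{1.1}
\mathbb{P}[\mathbf{G}(m)=y\,|\,\mathbf{G}(0)=x]=\det(\Delta^{j-i}w_m(y_j-x_i))_{1\le i,j\le n},
\end{equation}
where $\Delta$ is the forward difference operator and $w_m$ is a negative binomial weight.
Determinants of this shape can be summed over ordered configurations. A summation by parts moves
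$\Delta$ from one determinant to another, the boundary terms vanish because they have two equal
columns, and the result is again a determinant. In \cite{Jo} this is used to compose transition
functions and to find distribution functions. We will use it to compute a trace, and from the
trace a spectrum.

Put $N$ particles on the ring $\mathbb{Z}/L\mathbb{Z}$, at most one on each site, and let each
particle jump one step to the right at rate $1$ if that site is empty. This is the totally
asymmetric simple exclusion process (TASEP). Its generator $\G$ is a matrix of size $\binom LN$
with a simple eigenvalue $0$. The spectral gap
\begin{equation}
\gamma_{L,N}=\min\{-\re\lambda\,;\,\lambda\neq0\text{ is an eigenvalue of }\G\}
\notag
\end{equation}
is the exponential rate of convergence to equilibrium. Following Dhar, \cite{Dh}, Gwa and Spohn,
\cite{GS}, used the Bethe ansatz to predict that $\gamma_{L,L/2}\sim 6.509\ldots L^{-3/2}$. This
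is one of the classical derivations of the Kardar-Parisi-Zhang dynamical exponent $3/2$. For a
general density $\rho=N/L$ the prediction is, \cite{Ki}, \cite{GM1}, \cite{GM2},
\begin{equation}\label{1.2}
\gamma_{L,N}\sim\gamma_*\sqrt{\rho(1-\rho)}\,L^{-3/2},\qquad \gamma_*=13.018\ldots,
\end{equation}
and Prolhac, \cite{P1}, has given a corresponding description of the higher eigenvalues.

These calculations select particular solutions of the Bethe equations, guided by numerical work
on small systems, and find their asymptotics. This can give only an upper bound for the gap. To
prove (\ref{1.2}) one must also show that none of the exponentially many other eigenvalues lies
closer to the imaginary axis. The process is not reversible, so the usual variational principle
is not available, and to our knowledge the problem has remained open.

We will prove (\ref{1.2}) under the sole condition that $\min(N,L-N)\to\infty$, see theorem
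\ref{thm2.5}. In particular the density may tend to $0$ or $1$. We also prove that the eigenvalues
predicted in \cite{P1} are the only ones with real part of this order, see theorem \ref{thm2.3}.
There are three steps. The trace of a periodic analogue of (\ref{1.1}) is an argument-principle
integral, which lists all eigenvalues with their multiplicities, see theorem \ref{thm2.2}. Next,
an inequality valid for finite $L$ shows that the eigenvalues near the imaginary axis come from a
compact family of solutions. Finally we compare all solutions of the limiting equations, see
proposition \ref{prop2.4}. The last two steps are the new ones.

Determinantal transition functions for TASEP are due to Sch\"utz, \cite{Sc}, on the line, and to
Priezzhev, \cite{Pr}, and Baik and Liu, \cite{BL1}, \cite{BL2}, on the ring. Theorem \ref{thm2.1}
is a version of the formula in \cite{BL2}, and lemma \ref{lem3.1} is a form of the Cauchy identity
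of Motegi and Sakai, \cite{MS}. We include short proofs of both. Theorem \ref{thm2.2} is closely
related to the Riemann surface picture in \cite{P2} and to the work on completeness of the Bethe
ansatz in \cite{BDS} and \cite{IM}. The ordering of the Bethe roots in lemma \ref{lem3.2}, and the
curve that separates them, appear in the study of the largest eigenvalue of the five-vertex model
in \cite{GKW}. The best rigorous bound on the gap that we know comes from Schmid and Sly,
\cite{SS}, who proved that the mixing time is of order $L^2\min(N,L-N)^{-1/2}$. This bounds the
gap from below by an unspecified multiple of the right hand side of (\ref{1.2}). Limit theorems
for the height function at times of order $L^{3/2}$ are proved in \cite{BL1}, \cite{BL2},
\cite{BLL} and \cite{ACS}.

\section{Results}\label{sect2}

Let $1\le N<L$ and write
\begin{equation}
M=L-N,\qquad \rho=N/L,\qquad \br=M/L,\qquad \sigma=\sqrt{L\rho\br}.
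\notag
\end{equation}
Then $\sigma\to\infty$ if and only if $\min(N,M)\to\infty$, and
$\sigma/L^2=\sqrt{\rho\br}\,L^{-3/2}$. We lift the particles periodically to $\mathbb{Z}$ and let
$x_i+i$ be the position of particle number $i$. This gives a Markov process $x(t)$ on
\begin{equation}
W=\{x\in\mathbb{Z}^{\mathbb{Z}}\,;\,x_i\le x_{i+1},\ x_{i+N}=x_i+M\text{ for all }i\}.
\notag
\end{equation}
Set $\Delta f(d)=f(d+1)-f(d)$ and $\Delta^{-1}f(d)=\sum_{d'<d}f(d')$. Let
$f_t(d)=e^{-t}t^{|d|}/|d|!$ for $d\le0$, and $f_t(d)=0$ for $d>0$.

\begin{theorem}\label{thm2.1}
For $x,y\in W$ and $t\ge0$, the probability $\mathbb{P}[x(t)=y\,|\,x(0)=x]$ equals
\begin{equation}\label{2.1}
\frac1{2\pi i}\oint\frac{du}u\,
\det\Big(\sum_{m\in\mathbb{Z}}u^m\Delta^{i-j-mN}f_t(x_i-y_{j+mN})\Big)_{1\le i,j\le N},
\end{equation}
where the contour is a large circle around the origin.
\end{theorem}

Let $p(w)=w^N(1+w)^M$. The equation $p(w)=u$ has $L$ roots, which are distinct unless $u=0$ or
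$u=p_*:=p(-\rho)$. Let $A$ run through the $\binom LN$ ways of choosing $N$ of the roots, listed
with multiplicity, and put
\begin{equation}\label{2.2}
\lambda_A(u)=\sum_{w\in A}w,\qquad \xi_A(u)=\prod_{w\in A}(1+w)\prod_{w\notin A}(-w).
\end{equation}
Near any $u_0$ the roots are analytic functions of a fractional power of $u-u_0$. Let
$\ord(u_0,A)\ge0$ be the order of vanishing of $\xi_A-1$ at $u_0$, measured in powers of $u-u_0$.
It is an integer if $u_0\neq0,p_*$.

\begin{theorem}\label{thm2.2}
For $t\ge0$,
\begin{equation}\label{2.3}
\Tr e^{t\G}=\sum_{u,A}\ord(u,A)\,e^{t\lambda_A(u)}.
\end{equation}
Thus the eigenvalues of $\G$ are exactly the numbers $\lambda_A(u)$ for which $\xi_A(u)=1$, and
their algebraic multiplicities are given by the orders of vanishing.
\end{theorem}

Both theorems are proved in section \ref{subsect3.1}. To describe the limit of the spectrum, let
$\Sigma$ be the strip of all $\nu=\alpha+i\beta$ with $|\beta|\le\pi$. We keep this meaning of
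$\alpha$ and $\beta$ throughout. For $a\in\mathbb{Z}+1/2$ define
\begin{equation}\label{2.4}
\chi(\nu)=\frac1\pi\int_0^\infty q^2\log(1+e^{\nu-q^2/2})\,dq,\qquad
\kappa_a(\nu)=\sqrt{4\pi ia-2\nu}.
\end{equation}
We use principal branches in the interior of $\Sigma$ and extend to the boundary by continuity.
The function $\chi$ is that of Derrida and Lebowitz, \cite{DL}. An integration by parts gives
\begin{equation}\label{2.5}
\chi'(\nu)=\frac1\pi\int_0^\infty\log(1+e^{\nu-q^2/2})\,dq.
\end{equation}
For finite sets $P,H\subset\mathbb{Z}+1/2$ with $|P|=|H|$, let $I$ be their union as a multiset,
and set, as in \cite{P1},
\begin{equation}\label{2.6}
\chi_{P,H}=\chi+\frac13\sum_{a\in I}\kappa_a^3,\qquad\text{so that}\qquad
\chi_{P,H}'=\chi'-\sum_{a\in I}\kappa_a.
\end{equation}
A \emph{critical point} is a triple $(P,H,\nu)$ with $-\pi<\beta\le\pi$ and $\chi'_{P,H}(\nu)=0$.
Its \emph{value} is $\chi_{P,H}(\nu)$ and its multiplicity is the order of the zero. We will see
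that $\chi_{P,H}$ is analytic at every critical point, also when $\beta=\pi$.

\begin{theorem}\label{thm2.3}
Fix $R>0$ such that no critical value has real part $-R$. There are finitely many critical points
whose value has real part $>-R$. For all large $\sigma$ they are in one-to-one correspondence,
counting multiplicities, with the non-zero eigenvalues $\lambda$ of $\G$ that satisfy
$\re\lambda>-R\sigma/L^2$. An eigenvalue corresponding to $(P,H,\nu)$ satisfies
\begin{equation}\label{2.7}
\lambda=\frac{2\pi i(\rho-\br)}L\Big(\sum_{a\in P}a-\sum_{a\in H}a\Big)
+\frac{\sigma}{L^2}\big(\chi_{P,H}(\nu)+o(1)\big)
\end{equation}
as $\sigma\to\infty$, uniformly in $\rho$.
\end{theorem}

The proof is in section \ref{subsect3.2}. It remains to find the critical value with the largest
real part. Put $g_\alpha(y)=(\sqrt{\alpha^2+y^2}-\alpha)^{1/2}$. This function increases in $y\ge0$
and decreases in $\alpha$, and
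\begin{equation}\label{2.8}
\re\kappa_a=g_\alpha(|2\pi a-\beta|),\qquad
\im\kappa_a=\operatorname{sgn}(a)\,g_{-\alpha}(|2\pi a-\beta|).
\end{equation}
Define
\begin{equation}\label{2.9}
\gamma_*=\max_{\alpha\in\mathbb{R}}
\Big(4\alpha g_\alpha(\pi)+\frac43g_\alpha(\pi)^3-\chi(\alpha)\Big).
\end{equation}

\begin{proposition}\label{prop2.4}
The maximum in (\ref{2.9}) is attained at a unique point $\nu_1\in(0,4)$, and $0<\gamma_*<18.2$.
The triples $(\{\pm1/2\},\{\mp1/2\},\nu_1)$ are simple critical points with value $-\gamma_*$.
Every other solution of $\chi'_{P,H}(\nu)=0$ with $\nu\in\Sigma$ has $\alpha>9/2$ and
\begin{equation}\label{2.10}
\re\chi_{P,H}(\nu)\le-\frac{4(2\alpha)^{5/2}}{15\pi}+\frac{\pi}{\sqrt{2\alpha}}<-19.5.
\end{equation}
\end{proposition}

\begin{proof}
From $(\im\kappa_a)^2=(\re\kappa_a)^2+2\alpha$ we get
\begin{equation}\label{2.11}
\tfrac13\re\kappa_a^3=-2\alpha\re\kappa_a-\tfrac23(\re\kappa_a)^3.
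\end{equation}
Hence, if $I=\{1/2,-1/2\}$ and $\nu=\alpha$ is real, then $-\chi_{P,H}$ is the function maximized
in (\ref{2.9}). The derivative $\chi'_{P,H}(\alpha)=\chi'(\alpha)-2g_\alpha(\pi)$ has a positive
derivative. It is negative at $0$, since $\chi'(0)<1$. It is positive at $4$, since
$\chi'(4)>8^{3/2}/(3\pi)>2.4$ and $g_4(\pi)<1.0423$. This gives $\nu_1$. Since $\chi(0)<1$ we have
$\gamma_*>\frac43\pi^{3/2}-1>0$. Since $\chi>0$ on $\mathbb{R}$, and the first two terms in
(\ref{2.9}) have derivative $2g_\alpha(\pi)>0$, we have
$\gamma_*<16g_4(\pi)+\frac43g_4(\pi)^3<18.2$.

Now consider any solution of $\chi'(\nu)=\sum_{a\in I}\kappa_a$. By complex conjugation we may
assume that $0\le\beta\le\pi$. We claim that
\begin{equation}\label{2.12}
0\le\im\chi'(\nu)\le\im\kappa_{1/2}.
\end{equation}
It is enough to take $\beta<\pi$. The lower bound is clear from (\ref{2.5}). For the upper bound
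put $\omega=(q^2+\kappa_{1/2}^2)/2$, so that $0<\im\omega\le\pi$ and
$1+e^{\nu-q^2/2}=1-e^{-\omega}$. The quotient $(1-e^{-\omega})/\omega=\int_0^1e^{-s\omega}ds$ has
negative imaginary part. Therefore $\arg(1-e^{-\omega})\le\arg\omega=\arg(1+\kappa_{1/2}^2/q^2)$.
Integrating, and using $\int_0^\infty\log(1+\kappa^2/q^2)dq=\pi\kappa$ for $\re\kappa>0$, we obtain
(\ref{2.12}).

The set $I$ is not empty. Indeed, by (\ref{2.5}), $\chi'(\nu)>0$ if $\beta=0$, $\chi'(\nu)<0$ if
$\beta=\pi$ and $\alpha\le0$, and $\im\chi'(\nu)>0$ otherwise. Suppose that all $a\in I$ are
positive. Then $\im\chi'\ge2\im\kappa_{1/2}$ by (\ref{2.8}), so $\im\kappa_{1/2}=0$ by
(\ref{2.12}). This means that $\beta=\pi$ and $\alpha\le0$. But then $\chi'<0$, whereas all
$\re\kappa_a\ge0$. Hence $I$ contains some $b<0$. If $I=\{a,b\}$, then
$\im\kappa_a+\im\kappa_b\ge0$ forces $2\pi a-\beta\ge2\pi|b|+\beta$. For $a=1/2$ this gives
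$b=-1/2$ and $\beta=0$, which is the case treated above. So for every other solution, either
$I=\{a,b\}$ with $a\ge3/2$ and $b\le-1/2$, or $|I|\ge4$.

Assume that such a solution has $\alpha\le9/2$, and let $g=g_{9/2}\le g_\alpha$. We have $g(0)=0$,
and $g$ is concave because its inverse $g\mapsto g\sqrt{g^2+9}$ is convex. In the first case,
\begin{equation}
\sum_{a\in I}\re\kappa_a\ge g(3\pi-\beta)+g(\pi+\beta)\ge g(3\pi)+g(\pi).
\notag
\end{equation}
In the second case, since no index occurs more than twice,
\begin{equation}
\sum_{a\in I}\re\kappa_a\ge2g(\pi-\beta)+2g(\pi+\beta)\ge2g(2\pi)\ge g(3\pi)+g(\pi).
\notag
\end{equation}
Thus $\re\chi'(\nu)\ge g(3\pi)+g(\pi)>2.43+0.99$.

To get a contradiction we use a simple estimate. Let $q_0>0$ and $h=(q_0^2-q^2)/2$. Then
$|h|\ge q_0|q-q_0|/2$ for $0\le q<q_0$, and $|h|\ge q_0|q-q_0|$ for $q>q_0$. Hence, for decreasing
$\phi\ge0$,
\begin{equation}\label{2.13}
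\int_0^\infty\phi(|h|)\,dq\le\frac3{q_0}\int_0^\infty\phi(s)\,ds.
\end{equation}
Take $q_0=3$ and write $\log(1+e^h)=h_++\log(1+e^{-|h|})$. This gives
\begin{equation}
\re\chi'(\nu)\le\chi'(9/2)\le\frac9\pi+\frac\pi{12}<3.2,
\notag
\end{equation}
which is a contradiction. So $\alpha>9/2$.

Finally take $q_0=\sqrt{2\alpha}>3$. By (\ref{2.11}) and the equation $\chi'_{P,H}(\nu)=0$,
\begin{equation}
\re\chi_{P,H}(\nu)\le\re\chi(\nu)-2\alpha\re\chi'(\nu)
=-\frac2\pi\int_0^\infty h\log|1+e^{h+i\beta}|\,dq.
\notag
\end{equation}
The logarithm differs from $h_+$ by at most $-\log(1-e^{-|h|})\le1/(e^{|h|}-1)$. The term $h_+$
contributes $-4q_0^5/(15\pi)$. By (\ref{2.13}) with $\phi(s)=s/(e^s-1)$, the rest contributes at
most $\pi/q_0$. This proves (\ref{2.10}).
\end{proof}

Taking $R=19$ in theorem \ref{thm2.3} we obtain our main result.

\begin{theorem}\label{thm2.5}
If $\min(N,L-N)$ is large enough, then exactly two non-zero eigenvalues of $\G$, counted with
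multiplicity, have real part greater than $-19\sqrt{\rho\br}\,L^{-3/2}$. As $\min(N,L-N)\to\infty$
they satisfy
\begin{equation}
\lambda_\pm=\pm\frac{2\pi i(2\rho-1)}L-(\gamma_*+o(1))\sqrt{\rho(1-\rho)}\,L^{-3/2}.
\notag
\end{equation}
In particular $\gamma_{L,N}\sim\gamma_*\sqrt{\rho(1-\rho)}\,L^{-3/2}$.
\end{theorem}

\begin{remark}
The equation $\chi'(\nu_1)=2g_{\nu_1}(\pi)$ is the one solved numerically in \cite{GS} and
\cite{GM1}, with the result $\nu_1=3.515\ldots$ and $\gamma_*/2=6.509\ldots$. These values are not
used in the proofs, where the only numerical input is the evaluation of the elementary expressions
above.
\end{remark}

\begin{remark}
We do not treat the limit where $N$ stays bounded, in which the constant depends on $N$. Nor do we
treat the partially asymmetric process considered in \cite{Ki}, for which there is no determinant
like (\ref{2.1}).
\end{remark}

\section{Proofs}\label{sect3}

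Throughout this section $z=1+w$.

\subsection{Proofs of theorems \ref{thm2.1} and \ref{thm2.2}}\label{subsect3.1}

For $u\neq0,p_*$ and $A=\{w_1,\dots,w_N\}$ define
\begin{equation}
\Psi_A(x)=\det(z_k^{x_i}w_k^{i})_{1\le k,i\le N},\qquad
\Phi_A(x)=\det(z_k^{-x_i-1}w_k^{-i})_{1\le k,i\le N}.
\notag
\end{equation}
For all $n\in\mathbb{Z}$ we have
\begin{equation}
\Delta^nf_t(d)=\frac1{2\pi i}\oint_{|w|=3}z^{d-1}w^ne^{tw}\,dw.
\notag
\end{equation}
Let $|u|$ be large and put $F(w)=z^{x_i-y_j-1}w^{i-j}e^{tw}$. The sum of $Fp/p'$ over the roots of
$p(w)=u$ is the integral of $Fp/(2\pi i(p-u))$ over a circle enclosing all the roots, minus the
same integral over $|w|=3$. Expand $p/(p-u)$ in powers of $u/p$ on the first circle and in powers
of $p/u$ on the second. We find that this sum is the $(i,j)$ entry in (\ref{2.1}). By the
Cauchy-Binet identity, (\ref{2.1}) therefore equals
\begin{equation}\label{3.1}
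\frac1{2\pi i}\oint\frac{du}u\sum_Ae^{t\lambda_A}\Psi_A(x)\Phi_A(y)\prod_{w\in A}\frac{p(w)}{p'(w)}.
\end{equation}

The generator of $x(t)$ is $\sum_{i=1}^N1_{x_i<x_{i+1}}\Delta_{x_i}$. The operator $\Delta_{x_i}$
multiplies the $k$'th entry in column $i$ of $\Psi_A$ by $w_k$. If $x_i=x_{i+1}$, the new column
equals column $i+1$ when $i<N$, and $u$ times the first column when $i=N$. So the indicators can
be dropped, and $\Psi_A$ is an eigenfunction with eigenvalue $\lambda_A$. The generator is a
bounded matrix with finitely many entries in each row. Expanding the exponential in a power
series, we see that it is enough to prove theorem \ref{thm2.1} for $t=0$.

For $t=0$ the number $\Delta^{i-j}f_0(x_i-y_j)$ vanishes unless
\begin{equation}\label{3.2}
j\le i\text{ and }x_i\le y_j,\qquad\text{or}\qquad j>i\text{ and }x_i>y_j.
\end{equation}
In particular the entries in (\ref{2.1}) are Laurent polynomials in $u$. The constant term of the
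determinant is a signed sum of the products
$\prod_{i=1}^N\Delta^{i-\pi(i)}f_0(x_i-y_{\pi(i)})$. Here $\pi$ runs over the bijections of
$\mathbb{Z}$ with $\pi(i+N)=\pi(i)+N$ and $\sum_{i=1}^N(\pi(i)-i)=0$. For such a $\pi$ the number
\begin{equation}
\#\{j\le i\,;\,\pi(j)>i\}-\#\{j>i\,;\,\pi(j)\le i\}
\notag
\end{equation}
does not depend on $i$, and its sum over a period is $\sum_{i=1}^N(\pi(i)-i)$. So it is zero. If
$\pi$ is not the identity, there is thus an $i$ with $\pi(i)>i$ and an $i'>i$ with $\pi(i')\le i$.
If the product were non-zero, (\ref{3.2}) would give
$x_{i'}\le y_{\pi(i')}\le y_{\pi(i)}<x_i$, which is impossible. Only the identity contributes, and
it gives $\delta_{x,y}$. This proves theorem \ref{thm2.1}.

To take the trace we need the following finite-volume counterpart of the convolution lemma in
\cite{Jo}.

\begin{lemma}\label{lem3.1}
Let $w_k,\tilde w_l\in\mathbb{C}\setminus\{0,-1\}$, $1\le k,l\le n$, let $\tilde z_l=1+\tilde w_l$,
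and put
\begin{equation}
K(d,n)_{kl}=\frac{(z_k/\tilde z_l)^d(w_k/\tilde w_l)^n-w_k/\tilde w_l}{w_k-\tilde w_l},
\notag
\end{equation}
extended by continuity to $w_k=\tilde w_l$. Then, for $d\ge0$,
\begin{equation}\label{3.3}
\sum_{0\le x_1\le\dots\le x_n<d}\det(z_k^{x_i}w_k^i)\det(\tilde z_l^{-x_i-1}\tilde w_l^{-i})
=\det K(d,n).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$, empty determinants being $1$. For $d=0$ both sides vanish, since
$K(0,n)_{kl}=\sum_{j=1}^{n-1}w_k^j\tilde w_l^{-j-1}$ has rank less than $n$. Introduce the column
vectors $a_n=(z_k^dw_k^n)_k$ and $b=(\tilde z_l^{-d-1}\tilde w_l^{-n})_l$. A direct computation
gives the summation by parts relations
\begin{equation}
K(d+1,n)=K(d,n)+a_nb^T,\qquad K(d+1,n-1)=K(d,n)-a_{n-1}b^T,
\notag
\end{equation}
where all matrices are $n\times n$. Hence
\begin{equation}
\det K(d+1,n)-\det K(d,n)
=-\det\begin{pmatrix}K(d,n)&a_n\\ b^T&0\end{pmatrix}
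=-\det\begin{pmatrix}K(d+1,n-1)&a_n\\ b^T&0\end{pmatrix},
\notag
\end{equation}
the last step by row operations. Expand along the last row and column, and apply the induction
hypothesis to the minors of $K(d+1,n-1)$. The result is the sum of the terms with $x_n=d$ in the
left hand side of (\ref{3.3}), with both determinants expanded along their last columns. So the
two sides of (\ref{3.3}) have the same increments in $d$.
\end{proof}

The product of $-w$ over all the roots is $-u$. Hence, for $u\neq0$,
\begin{equation}\label{3.4}
\xi_A=(-1)^{N-1}u\prod_{w\in A}\frac zw,\qquad \xi_A^N=\prod_{w\in A}z^L.
\end{equation}
The configurations on the ring correspond bijectively to the $x\in W$ with
$0\le x_1\le\dots\le x_N\le M$. Apply lemma \ref{lem3.1} with $n=N$, $d=M+1$ and $\tilde w_k=w_k$.
Since all $p(w_k)$ are equal,
\begin{equation}
K(M+1,N)_{kl}=\delta_{kl}\frac{p'(w_k)}{p(w_k)}-\frac1{z_lw_l}.
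\notag
\end{equation}
Using $u\,dw/du=p/p'$ and (\ref{3.4}) we obtain
\begin{equation}\label{3.5}
\prod_{w\in A}\frac{p(w)}{p'(w)}\sum_{0\le x_1\le\dots\le x_N\le M}\Psi_A(x)\Phi_A(x)
=1-\sum_{w\in A}\frac{p(w)}{zw\,p'(w)}=\frac{u\,\xi_A'(u)}{\xi_A(u)}.
\end{equation}

Let $(\tau x)_i=x_{i+1}+1$ be the configuration $x$ with the labels shifted by one. The process on
the ring is back in its initial state exactly when $x(t)=\tau^kx(0)$ for some $k\ge0$. A cyclic
permutation of the columns shows that $\Phi_A(\tau x)=\xi_A^{-1}\Phi_A(x)$. As $|u|\to\infty$ we
have $|\xi_A|\sim|u|$ for every $A$, so on a large circle we can sum the geometric series in $k$.
By (\ref{3.1}) and (\ref{3.5}),
\begin{equation}
\Tr e^{t\G}=\frac1{2\pi i}\oint\sum_Ae^{t\lambda_A(u)}\frac{\xi_A'(u)}{\xi_A(u)-1}\,du.
\notag
\end{equation}
The integrand is single-valued, since we sum over all $A$. Near any point $u_0$ the term with
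index $A$ equals $(\ord(u_0,A)e^{t\lambda_A(u_0)}+o(1))/(u-u_0)$. The residue theorem now gives
(\ref{2.3}), and theorem \ref{thm2.2} is proved.

\subsection{Proof of theorem \ref{thm2.3}}\label{subsect3.2}

Below, $c$ and $C$ are positive constants. They, and the constants in the $O$-terms, do not depend
on $L$ and $N$. At $u=0$ the roots are $0$ and $-1$. The only solution of $\xi_A(0)=1$ is
$A=\{0,\dots,0\}$, which gives the eigenvalue $0$. We write every other $u$ as
\begin{equation}
u=-p_*e^\nu,\qquad\nu\in\Sigma.
\notag
\end{equation}
In the interior of $\Sigma$ the roots are distinct analytic functions of $\nu$, and we extend them
to the boundary by continuity.

It is convenient to use the coordinate $\zeta=\log(-\rho z/(\br w))$, $|\im\zeta|\le\pi$, and the
function $Q(\zeta)=\rho e^{-\br\zeta}+\br e^{\rho\zeta}$. Then
\begin{equation}\label{3.6}
z=\frac{\br e^{\rho\zeta}}{Q(\zeta)},\qquad w=-\frac{\rho e^{-\br\zeta}}{Q(\zeta)},\qquad
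\frac{p(w)}{p_*}=Q(\zeta)^{-L}.
\end{equation}
The quantity $v=w+\rho$ equals $Q'/Q$, and $dv/d\zeta=-wz=(\rho-v)(\br+v)$. This can be written
\begin{equation}\label{3.7}
dv=\rho\br\,d\zeta+(\rho-\br-v)\,d\log Q.
\end{equation}

Let $\Gamma$ be the curve
\begin{equation}
w=-\frac{\sin\rho\theta}{\sin\theta}e^{-i\br\theta},\qquad
z=\frac{\sin\br\theta}{\sin\theta}e^{i\rho\theta},\qquad|\theta|<\pi.
\notag
\end{equation}
On $\Gamma$ we have $\im\zeta=\theta$, $Q=e^{-V/L}$ and $p/p_*=e^V$, where
\begin{equation}
V=L\big(\psi(\theta)-\rho\psi(\rho\theta)-\br\psi(\br\theta)\big),\qquad
\psi(\theta)=\log\frac\theta{\sin\theta}=\frac{\theta^2}6+\cdots.
\notag
\end{equation}
The function $\psi$ is a power series in $\theta^2$ with positive coefficients, and
$0<1-\rho^{2k+1}-\br^{2k+1}\le4k\rho\br$ for $k\ge1$. Hence $V$ is a power series in $\theta^2$
with positive coefficients, and for $0\le\theta\le1$,
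\begin{equation}\label{3.8}
V=\tfrac12\sigma^2\theta^2(1+O(\theta^2)),\qquad dV/d\theta=\sigma^2\theta(1+O(\theta^2)).
\end{equation}
On the upper half of $\Gamma$ we regard $\theta$ and $J=\im w$ as functions of $V\in[0,\infty)$.
The positivity of the coefficients shows that
\begin{equation}\label{3.9}
\frac{\theta(V)}{\sqrt V}\text{ is decreasing},\qquad
\theta'(V)\le\frac{\theta(V)}{2V},\qquad\theta(V)\le\frac{\sqrt{2V}}\sigma.
\end{equation}
The imaginary part of (\ref{3.7}), and an integration, give
\begin{equation}\label{3.10}
dJ=\rho\br\,d\theta+\frac JL\,dV,\qquad\rho\br\,\theta\le J\le\rho\br\,\theta e^{V/L}.
\end{equation}
In particular $J$ increases to infinity, so $\Gamma$ divides the plane into a right part containing
$0$ and a left part containing $-1$.

For $|\beta|<\pi$ no root lies on $\Gamma$. Let $\Omega=\Omega(\nu)$ be the set of roots to the
right of $\Gamma$, extended to $|\beta|=\pi$ by continuity. Define
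\begin{equation}\label{3.11}
s(\nu)=\frac1\pi\int_0^\infty\log(1+e^{\nu-V})\,\theta'(V)\,dV,\quad
r(\nu)=\frac1{\pi L}\int_0^\infty\log(1+e^{\nu-V})\,J(V)\,dV.
\end{equation}

\begin{lemma}\label{lem3.2}
For $\nu\in\Sigma$ the set $\Omega$ consists of $N$ roots, and $|1+w|\ge|1+w'|$ whenever
$w\in\Omega$ and $w'$ is one of the other roots. Moreover,
\begin{equation}\label{3.12}
\sum_{w\in\Omega}\log z=\rho s,\qquad\xi_\Omega=e^s,\qquad\lambda_\Omega=\rho\br s+r.
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $|\beta|<\pi$. As $\alpha\to-\infty$, $N$ roots tend to $0$ and
the others tend to $-1$. Hence $|\Omega|=N$, and the inequality is strict for very negative
$\alpha$. If equality held for some $\nu$, then also $|w|=|w'|$, because $|p(w)|=|p(w')|$. This
would give $w'\in\{w,\bar w\}$, which is impossible since $\Gamma$ is symmetric about the real
axis. So the inequality is strict in the whole open strip.

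Let $\phi(w)$ be $w$ or $\log(1+w)$, and integrate $\phi\,d\log(1-u/p)$ around the region to the
right of $\Gamma$. The pole at $0$ does not contribute since $\phi(0)=0$, and the arc at infinity
does not contribute since $L\ge2$. After an integration by parts, and by the symmetry of $\Gamma$,
\begin{equation}
\sum_{w\in\Omega}\phi(w)=\frac1\pi\int_{V=0}^\infty\log(1+e^{\nu-V})\,d(\im\phi).
\notag
\end{equation}
Since $\im\log z=\rho\theta$ on $\Gamma$, this and (\ref{3.10}) give the first and third
identities. By (\ref{3.4}), $\xi_\Omega e^{-s}$ is an $N$'th root of unity. It is continuous in
$\nu$ and tends to $1$ as $\alpha\to-\infty$, so it equals $1$.
\end{proof}

The next lemma excludes all solutions with $\alpha$ large, however the roots are chosen.

\begin{lemma}\label{lem3.3}
There is an absolute constant $\alpha_0$ with the following property. If $\sigma\ge1$,
$\alpha\ge\alpha_0$ and $\xi_A=1$, then $\re\lambda_A\le-c\alpha^2\sigma/L^2$.
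\end{lemma}

\begin{proof}
All the roots satisfy
\begin{equation}\label{3.13}
(|w|/\rho)^\rho(|z|/\br)^{\br}=e^{\alpha/L}.
\end{equation}
Use this relation to regard $|w|$, and hence $\re w=(|z|^2-|w|^2-1)/2$, as a function of
$|z|\in(0,\infty)$. By the inequality between the arithmetic and geometric means,
\begin{equation}
\frac{d\re w}{d\log|z|}=\br\Big(\br\,\frac{|z|^2}{\br^2}+\rho\,\frac{|w|^2}{\rho^2}\Big)
\ge\br e^{2\alpha/L}.
\notag
\end{equation}
Thus $\re w-\br e^{2\alpha/L}\log|z|$ increases with $|z|$. By lemma \ref{lem3.2}, its sum over $A$
is at most its sum over $\Omega$. Since $\xi_A=1$, (\ref{3.4}) gives $\sum_{w\in A}\log|z|=0$.
Consequently
\begin{equation}\label{3.14}
\re\lambda_A\le\frac1\pi\int_{V=0}^\infty\log|1+e^{\nu-V}|\,
\big(dJ-\rho\br e^{2\alpha/L}d\theta\big).
\end{equation}

Let $\alpha\ge1$ and put $E=e^{2\alpha/L}-e^{\alpha/L}$. The logarithm in (\ref{3.14}) differs
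from $(\alpha-V)_+$ by at most $\ell(V)=-\log(1-e^{-|\alpha-V|})$. By an integration by parts,
(\ref{3.10}) and (\ref{3.9}), the contribution of $(\alpha-V)_+$ is
\begin{equation}
\frac1\pi\int_0^\alpha\big(J-\rho\br e^{2\alpha/L}\theta\big)dV
\le-\frac{\rho\br E}\pi\int_0^\alpha\theta\,dV
\le-\frac{2\alpha}{3\pi}\rho\br E\,\theta(\alpha).
\notag
\end{equation}
By (\ref{3.10}) the remainder is at most
\begin{equation}\label{3.15}
\frac{\rho\br}L\int_0^\infty\ell\,\theta\,e^{V/L}dV
+\rho\br(e^{2\alpha/L}-1)\int_0^\infty\ell\,\theta'\,dV.
\end{equation}
By (\ref{3.9}) we have $\theta(V)\le\theta(\alpha)(1+|V-\alpha|)$. Also
$e^{V/L}\le e^{\alpha/L}e^{|V-\alpha|/2}$. So the first integral in (\ref{3.15}) is at most
$C\theta(\alpha)e^{\alpha/L}$. In the second integral the part $V\le\alpha/2$ is at most
$Ce^{-\alpha/2}\theta(\alpha)$. For $V\ge\alpha/2$ we have $\theta'(V)\le\theta(\alpha)/\alpha$ by
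(\ref{3.9}). So the second integral is at most $C\theta(\alpha)/\alpha$. Since
$e^{\alpha/L}/L\le E/\alpha$ and $e^{2\alpha/L}-1\le2E$, we conclude that
\begin{equation}
\re\lambda_A\le\rho\br E\,\theta(\alpha)\Big(-\frac{2\alpha}{3\pi}+\frac C\alpha\Big).
\notag
\end{equation}
The lemma follows, because $E\ge\alpha/L$, $\theta(\alpha)\ge\theta(1)\ge c/\sigma$ by (\ref{3.8}),
and $\rho\br/(L\sigma)=\sigma/L^2$.
\end{proof}

We turn to the region $\alpha\le\alpha_1$, where $\alpha_1$ is fixed. From now on the constants
may depend on $\alpha_1$. By (\ref{3.9}) and (\ref{3.10}),
\begin{equation}\label{3.16}
\sigma\theta'(V)\le(2V)^{-1/2},\qquad(L/\sigma)J(V)\le(2V)^{1/2}e^{V/2}.
\end{equation}
By (\ref{3.8}) and (\ref{3.10}), the products $\sigma\theta'(V)(2V)^{1/2}$ and
$(L/\sigma)J(V)(2V)^{-1/2}$ tend to $1$ as $\sigma\to\infty$, uniformly for bounded $V$. The
function $\log(1+e^{\nu-V})$ has at worst a logarithmic singularity, and it is $O(e^{-V})$ for
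$V\ge\alpha_1+1$. Substituting $V=q^2/2$ in (\ref{3.11}), we get
\begin{equation}\label{3.17}
\sigma s(\nu)\to\chi'(\nu),\qquad(L^2/\sigma)\,r(\nu)\to\chi(\nu),
\end{equation}
uniformly for $\nu\in\Sigma$ with $\alpha\le\alpha_1$. The same bounds give
\begin{equation}\label{3.18}
|s(\nu)|\le C/\sigma,\qquad\re s(\nu)\le\chi'(\alpha)/\sigma.
\end{equation}

Next we label the roots near $-\rho$. For $|\zeta|\le1$ we have
$Q(\zeta)=1+\frac12\rho\br\zeta^2(1+O(\zeta))$. Hence, in a disc around $0$ whose radius is an
absolute constant,
\begin{equation}\label{3.19}
L\log Q(\zeta)=\tfrac12\sigma^2\varphi(\zeta)^2,\qquad\varphi(\zeta)=\zeta+O(\zeta^2),
\end{equation}
with $\varphi$ univalent and real for real $\zeta$. By (\ref{3.6}), the roots in this disc are
given by $\sigma\varphi(\zeta)=\pm\kappa_a(\nu)$, $a\in\mathbb{Z}+1/2$. We denote them by
$w_a^\pm$, and their coordinates by $\zeta_a^\pm$. The function $\varphi$ is purely imaginary on
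$\Gamma$, and $\zeta>0$ corresponds to $-\rho<w<0$. Therefore, for bounded $a$ and $\nu$ and large
$\sigma$, the root $w_a^+$ belongs to $\Omega$ and $w_a^-$ does not. Let $A_{P,H}(\nu)$ be the set
obtained from $\Omega$ by removing $w_a^+$, $a\in H$, and adding $w_a^-$, $a\in P$.

\begin{lemma}\label{lem3.4}
There is a constant $C_1=C_1(\alpha_1)$ with the following property. If $\sigma\ge C_1$,
$\alpha\le\alpha_1$ and $\xi_A=1$, then $\alpha>-1$ and $A=A_{P,H}(\nu)$ for some
$P,H\subset[-C_1,C_1]$.
\end{lemma}

\begin{proof}
Adding a root to a set multiplies $\xi$ by $-z/w=(\br/\rho)e^\zeta$. Hence, by (\ref{3.12}),
\begin{equation}\label{3.20}
\xi_A=\exp\Big(s+\sum_{A\setminus\Omega}\zeta-\sum_{\Omega\setminus A}\zeta\Big).
\end{equation}
If $A=\Omega$, then $s=0$ by (\ref{3.18}). This is impossible by (\ref{3.11}), since $s>0$ if
$\beta=0$, $s<0$ if $|\beta|=\pi$ and $\alpha\le0$, and $\im s\neq0$ otherwise. So $A\neq\Omega$.

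At a root, $\log|z/\br|=\rho\re\zeta+\alpha/L$ by (\ref{3.6}). So by lemma \ref{lem3.2} the roots
in $\Omega$ are those with the largest $\re\zeta$. Let $\zeta_1$ be the coordinate of any root in
$\Omega\setminus A$, and $\zeta_2$ that of any root in $A\setminus\Omega$. Pair off the remaining
roots in these two sets and take absolute values in (\ref{3.20}). By (\ref{3.18}),
\begin{equation}\label{3.21}
0\le\re\zeta_1-\re\zeta_2\le\chi'(\alpha)/\sigma.
\end{equation}

Suppose that $\alpha\le-1$. At every root, $Q(\re\zeta)\ge|Q(\zeta)|=e^{-\alpha/L}\ge e^{1/L}$. By
(\ref{3.19}) this gives $|\re\zeta|\ge1/\sigma$ when $\sigma$ is large. Letting $\alpha\to-\infty$
we see, by continuity, that $\re\zeta$ is positive on $\Omega$ and negative at the other roots.
Then (\ref{3.21}) gives $\chi'(\alpha)\ge2$, which contradicts $\chi'(0)<1$. Hence $\alpha>-1$.

Now $\nu$ is bounded, so $\zeta_{1/2}^\pm=O(1/\sigma)$. The ordering of the roots gives
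$\re\zeta_1\ge\re\zeta^-_{1/2}$ and $\re\zeta_2\le\re\zeta^+_{1/2}$. Together with (\ref{3.21})
this shows that $\re\zeta=O(1/\sigma)$ for $\zeta=\zeta_1,\zeta_2$. In the identity
\begin{equation}
2\rho\br\,e^{(\rho-\br)\re\zeta}(1-\cos\im\zeta)=Q(\re\zeta)^2-|Q(\zeta)|^2
\notag
\end{equation}
both terms on the right are then $1+O(1/L)$. So $\im\zeta=O(1/\sigma)$ as well. Thus $\zeta_1$ and
$\zeta_2$ are of the form $\zeta_a^+$ and $\zeta_b^-$ with $a$ and $b$ bounded.
\end{proof}

Fix $P$ and $H$, possibly empty, and let $A=A_{P,H}(\nu)$. Put
\begin{equation}
s_{P,H}=s+\sum_{a\in P}\zeta_a^--\sum_{a\in H}\zeta_a^+,\qquad
n=\sum_{a\in P}a-\sum_{a\in H}a,
\notag
\end{equation}
so that $\xi_A=\exp s_{P,H}$. We claim that, uniformly on compact subsets of $\Sigma$,
\begin{equation}\label{3.22}
\sigma s_{P,H}\to\chi'_{P,H},\qquad
\frac{L^2}\sigma\Big(\lambda_A-\rho\br s_{P,H}-\frac{2\pi i(\rho-\br)n}L\Big)\to\chi_{P,H}
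\end{equation}
as $\sigma\to\infty$. The first limit follows from (\ref{3.17}) and
$\sigma\zeta_a^\pm\to\pm\kappa_a$. For the second, note that $v=Q'/Q=\rho\br\zeta(1+O(\zeta))$.
Integrating (\ref{3.7}) gives
\begin{equation}
w+\rho=\rho\br\zeta+(\rho-\br)\log Q(\zeta)-\tfrac13(\rho\br)^2\zeta^3(1+O(\zeta)).
\notag
\end{equation}
Here $\log Q(\zeta_a^\pm)=(2\pi ia-\nu)/L$ and $(\rho\br)^2/\sigma^3=\sigma/L^2$. Insert this in
$\lambda_A=\lambda_\Omega+\sum_Pw_a^--\sum_Hw_a^+$, and use $|P|=|H|$, (\ref{3.12}) and
(\ref{3.17}). This proves (\ref{3.22}). In particular $s_{P,H}$ is small, so that
$s_{P,H}=\log\xi_A$ with the principal branch, and $\xi_A=1$ is equivalent to $s_{P,H}=0$.

We also need (\ref{3.22}) in a full neighbourhood of a boundary point $\nu_0=\alpha+i\pi$ with
$\alpha>0$. The roots are distinct there, so they continue analytically to $\im\nu>\pi$, where we
put $\nu'=\nu-2\pi i\in\Sigma$. The continuation of $\kappa_a(\nu)$ is $\kappa_{a-1}(\nu')$ for
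$a\neq1/2$, and $-\kappa_{-1/2}(\nu')$ for $a=1/2$. The two roots $w_{1/2}^\pm$ are the only ones
on $\Gamma$ at $\nu_0$, and they change sides. Hence $A_{P,H}(\nu)$ continues to $A_{P',H'}(\nu')$,
where $P'$ and $H'$ agree with $P-1$ and $H-1$ except at the point $-1/2$, and
\begin{equation}
-1/2\in P'\iff1/2\notin H,\qquad-1/2\in H'\iff1/2\notin P.
\notag
\end{equation}
The map $(P,H)\mapsto(P',H')$ is a bijection which preserves $n$ and does not depend on $L$ and
$N$. The left hand sides in (\ref{3.22}) are thus analytic in a disc around $\nu_0$, and they
converge uniformly on both halves of it. It follows that $\chi_{P,H}$ continues analytically to
the disc and that (\ref{3.22}) holds there. Solutions near the lower boundary of $\Sigma$, with
$\alpha>0$, are in this way identified with solutions near the upper boundary.

We can now finish the proof. By proposition \ref{prop2.4}, the critical points whose value has
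real part $>-R$ lie in a compact set on which $\alpha\ge\nu_1>0$. For these points
$\sum_I\re\kappa_a=\re\chi'(\nu)$ is bounded, so by (\ref{2.8}) only finitely many pairs $(P,H)$
occur. Each $\chi'_{P,H}$ is analytic and non-constant near this compact set. Hence there are
finitely many such critical points.

By theorem \ref{thm2.2} and lemmas \ref{lem3.3} and \ref{lem3.4}, when $\sigma$ is large every
non-zero eigenvalue with $\re\lambda>-R\sigma/L^2$ comes from a zero of some $s_{P,H}$. Here
$(P,H)$ lies in a fixed finite set and $\nu$ in a fixed compact set. By (\ref{3.22}) and the choice
of $R$, these zeros can accumulate only at critical points whose value has real part $>-R$.
Conversely, near such a critical point of multiplicity $k$, Hurwitz's theorem shows that $s_{P,H}$
has exactly $k$ zeros for large $\sigma$. Since $u=-p_*e^\nu$ is a local coordinate there, their
orders are the numbers $\ord(u,A)$ in (\ref{2.3}). At these zeros (\ref{3.22}) gives (\ref{2.7}).
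The corresponding eigenvalues have real part $>-R\sigma/L^2$, and they are non-zero since
$\re\chi_{P,H}\le-\gamma_*<0$ at every critical point. This proves theorem \ref{thm2.3}.

\end{document}
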